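# Galois groups over local fields in quasi-polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that computes the Galois group of a wildly ramified irreducible polynomial of degree $n$ over a non-archimedean local field. Its running time is $n^{O(m)}$ times a polynomial in the size of the input, where $m\le\log_p n$ is the number of wild ramification breaks. The time is therefore always quasi-polynomial, although the group can have exponential order. It is polynomial for any bounded number of breaks, and hence for any bounded number of distinct indices of inseparability.

## 1. Introduction

Let $K$ be a local field with finite residue field $k_0$ of characteristic $p$. Fejzullahu and Keating [FK] classify, by Eisenstein trinomials, the totally ramified extensions of $K$ of $p$-power degree with two indices of inseparability. They also determine the splitting fields. These extensions have a single ramification break.

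For arbitrary extensions, good families of defining polynomials are known [Mo, G+]. The harder problem is to get the Galois group from the polynomial. Lenstra [Le, Problem 3.9] asked in 1992 whether this can be done in polynomial time. The known results are as follows.

* The tamely ramified case is classical.
* Greve and Pauli [GP] treat Eisenstein polynomials whose ramification polygon has one segment. Greve [Gr] treats two segments.
* In general one can construct the splitting field [MPS]. Its degree can be exponential in the degree $n$ of the polynomial. For example, a Sylow $p$-subgroup of $S_n$ is a Galois group over $k_0((t))$.
* Doris [Do] gives general resolvent algorithms that work well in small degree. He identifies ramification polygons with many segments as the difficult case.

To my knowledge, no subexponential bound was known in general, and no polynomial bound was known even for three breaks.

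### Results

Let $f\in\mathcal O_K[X]$ be monic and separable of degree $n$, with Galois group $G$. The *wild breaks* of an irreducible factor of $f$ are the numbers $u>0$ at which the orbits of the upper ramification group $G^u$ on its roots change. Let $m$ be the largest number of wild breaks of a factor. Then $m\le\log_p n$. We exclude the tame case $m=0$, so that $p\le n$. Put
$$\ell=\log_2|k_0|+v_K(\operatorname{disc}f)+e_K,$$
where the term $e_K=v_K(p)$ is omitted in characteristic $p$.

**Theorem 1.** *There is a deterministic algorithm with the following behaviour. Its input is $K$, $f$, and an upper bound $\tau$ for the degree of the maximal tame subextension of the splitting field of $f$. For some numbering of the roots, it outputs generators of $G\le S_n$, generators of the inertia and wild inertia subgroups, and a Frobenius element. It uses*
$$(n\tau)^{O(m)}\,\ell^{O(1)}$$
*bit operations. The implied constants are absolute.*

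**Corollary 2.**

1. *If $f$ is irreducible, its Galois group can be computed in time $n^{O(m)}\ell^{O(1)}$, and so in time $n^{O(\log_p n)}\ell^{O(1)}$. The same holds if $f$ has a bounded number of irreducible factors.*
2. *If $f$ is Eisenstein with $d$ distinct indices of inseparability, the time is $n^{O(d)}\ell^{O(1)}$.*
3. *For arbitrary $f$, the time is $\exp(n^{1/2+o(1)})\,\ell^{O(1)}$.*

*Proof.* For irreducible $f$ one may take $\tau=n^4$ [Le, after Problem 3.11]. For $c$ factors one may therefore take $\tau=n^{4c}$. This gives (1).

For (2), the Herbrand function is $\frac1n\min_j(i_j+p^jx)$, where the $i_j$ are the indices of inseparability [He, Corollary 6.11]. Hence $m\le d-1$.

For (3), the tame quotient of $G$ is an extension of one cyclic subquotient of $S_n$ by another. Landau's bound on the order of a permutation then allows $\tau=\exp(O(\sqrt{n\log n}))$. ∎

These results fall short of a complete answer to Lenstra's question: polynomial time for unbounded $m$ remains open. I make no claim about practical efficiency.

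### Method

The main case is a tower of Artin–Schreier covers of the affine line. The difficulty is to decide whether a character of a large $p$-group is trivial on the Galois group, without constructing the splitting field.

We realise the given cover as one fibre of a cover of an auxiliary line whose local monodromy is explicit and cyclic. A character can then be read off from the local data (Corollary 10). The main step shows that such an auxiliary cover can be carried through a whole layer of the tower, at the cost of a factor $n^{O(1)}$ in its size (Proposition 11). Finally, we use the trinomials of [FK] to move $p$-adic problems to characteristic $p$ without changing the group.

Several ideas are borrowed. The auxiliary cover is an effective form of Harbater's patching [Ha2]. The cyclic pieces are Dwork's splitting functions [Dw]. The descent through subgroups follows Stauduhar [St]. The reductions use theorems of Harbater–Katz–Gabber and of Deligne.

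### Standard subroutines

We use the polynomial-time algorithms for permutation groups [Ss] and for finite fields of characteristic $p\le n$ [Le, §2.8]. Over local fields, we factor polynomials and present each resulting field by an unramified extension and an Eisenstein polynomial [CG, Pa]. This takes time and precision polynomial in $n$ and $\ell$. It is deterministic because $p\le n$.

## 2. Three lemmas

In §§2–5 we fix $n\ge p$ and a finite field $k$ of characteristic $p$ with $|k|>n$. Put $R=k[s]$. Let $\Gamma$ be the Galois group of a separable closure of $k(s)$, chosen to contain the separable algebraic elements of $k((s))$.

If $u$ is integral over $R$, let $\deg u$ be the maximum of $-v(u)$ over the valuations $v$ above $s=\infty$, normalised by $v(s)=-1$. A $\Gamma$-invariant integral element is a polynomial of this degree.

Write $U_d$ for the group of upper unitriangular $d\times d$ matrices. A *representation* of a finite $p$-group $G$ will mean a homomorphism $G\to U_d(\mathbb F_p)$ with $d\le2n+1$. It acts on row vectors. The operator $F$ raises every entry of a vector or matrix to the $p$-th power.

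For any $\mathbb F_p$-algebra $\Lambda$, the map $1-F$ is bijective on $s\Lambda[[s]]$. Likewise, if $E\equiv1\pmod s$ is a matrix over $\Lambda[[s]]$, then $Y=E\,F(E)F^2(E)\cdots$ is the unique solution of $Y=E\,F(Y)$ with $Y\equiv1\pmod s$.

**Lemma 3.** *Suppose that $E\in U_d(R)$ has entries of degree at most $\delta$, and that $Y\in U_d(k[[s]])$ satisfies $Y=E\,F(Y)$. Then the entries of $Y$ are separable and integral over $R$, of degree at most $d\delta$.*

*Proof.* We have $Y_{ab}-Y_{ab}^p=\sum_{a<c\le b}E_{ac}Y_{cb}^p$. Induction on $b-a$ gives separability, integrality, and $\deg Y_{ab}^p\le(b-a)\delta$. ∎

**Lemma 4.** *Let $\rho:G\to U_d(\mathbb F_p)$ and $\rho':G\to U_{d'}(\mathbb F_p)$ be representations, with $\rho$ faithful. There is a polynomial map $C:U_d\to U_{d'}$ over $\mathbb F_p$, of degree at most $pd^2$, such that*
$$C(1)=1,\qquad C(X\rho(g))=C(X)\rho'(g)\quad(g\in G).$$

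*Proof.* Identify $G$ with $\rho(G)$. List the entries above the diagonal as $u_1,u_2,\dots$, in order of distance from the diagonal. Let $G_j$ be the subgroup of $G$ on which $u_1,\dots,u_j$ vanish. For $g\in G_{j-1}$ we have
$$u_l(Xg)=u_l(X)\quad(l<j),\qquad u_j(Xg)=u_j(X)+u_j(g).$$

Let $\theta$ be the product of the polynomials $-u_j^{p-1}$ over those $j$ with $G_j\ne G_{j-1}$. We have $\sum_{c\in\mathbb F_p}(u+c)^{p-1}=-1$. Descending induction on $j$ therefore shows that $\sum_{g\in G_j}\theta(Xg)$ is the product of the factors of $\theta(X)$ with index at most $j$. In particular $\sum_{g\in G}\theta(Xg)=1$.

It follows that
$$C_0(X)=\sum_{g\in G}\theta(Xg)\rho'(g)^{-1}$$
is unitriangular. It satisfies $C_0(Xg)=C_0(X)\rho'(g)$. Take $C=C_0(1)^{-1}C_0$. ∎

The sum defining $C$ may be exponentially long. We use $C$ only to prove estimates, and the algorithm never evaluates it.

Let $\operatorname{AH}(X)\in\mathbb F_p[[X]]$ be the reduction of the Artin–Hasse series $\exp\sum_{j\ge0}X^{p^j}/p^j$. For $g\in U_d(\mathbb F_p)$, let $\lambda(g)\in\mathbb F_p[g]$ be the nilpotent matrix with $\operatorname{AH}(\lambda(g))=g$. For a variable $h$, put
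$$E_g(h)=\operatorname{AH}(h\lambda(g)),\qquad Z_g(h)=\prod_{j\ge0}E_g(h^{p^j}).$$
Then $E_g$ is a polynomial in $h$ of degree less than $d$, and $Z_g=E_g\,F(Z_g)$.

**Lemma 5.** *For $C$ as in Lemma 4 and $g\in G$, the entries of*
$$C\big(XZ_{\rho(g)}(h)\big)\,Z_{\rho'(g)}(h)^{-1}$$
*are polynomials of degree $n^{O(1)}$ in $h$ and the entries of $X$.*

*Proof.* The map $(z_0,z_1,\dots)\mapsto\prod_j\operatorname{AH}(z_j\lambda(g)^{p^j})$ is a homomorphism from the additive group of Witt vectors to $U_d$ [S2, V.16]. It commutes with Frobenius. It sends the Teichmüller vector $[h]$ to $E_g(h)$, and it sends $\kappa\in W(\mathbb F_p)=\mathbb Z_p$ to $g^\kappa$.

Thus it sends $z=\sum_{j\ge0}[h^{p^j}]$ to $Z_g(h)$. Since $z-Fz=[h]$, a Galois automorphism over $\mathbb F_p(h)$ takes $z$ to $z+\kappa$ for some $\kappa\in\mathbb Z_p$. It therefore takes $Z_g(h)$ to $Z_g(h)g^\kappa$, with the same $\kappa$ for all unitriangular matrices $g$ of all sizes.

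By the equivariance of $C$, the coefficient of each monomial in $X$ in the displayed matrix is Galois invariant. By Lemma 3, applied over $\mathbb F_p[h]$, this coefficient is integral and has degree $n^{O(1)}$. So it is a polynomial in $h$ of that degree. ∎

## 3. Models

### The auxiliary line

Choose distinct points $\xi_0,\dots,\xi_n\in k$ on a line with coordinate $T$. Put
$$x_i=T-\xi_i,\qquad A=k[x_0^{-1},\dots,x_n^{-1}].$$
An element of $A[[s]]$ can be expanded at $\xi_i$ in $k((x_i))[[s]]$, and it can be evaluated at $T=\infty$. Both operations commute with $F$.

For $\sigma\ge1$ and $u=\sum c_{aj}s^ax^j\in k((x))[[s]]$, define the *size* of $u$ by
$$|u|_\sigma=\sup\{a/\sigma-j:\ c_{aj}\ne0\}.$$
The size of a matrix is the maximum size of its entries. We have
$$|u+v|_\sigma\le\max(|u|_\sigma,|v|_\sigma),\qquad |uv|_\sigma\le|u|_\sigma+|v|_\sigma,\qquad |Fu|_\sigma=p|u|_\sigma.$$
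The size does not increase when $\sigma$ increases. If $|u|_\sigma\le M$, then $u$ has a pole of order at most $M$, and its terms with $j\le J$ have $s$-degree at most $\sigma(M+J)$.

**Lemma 6.** *If $u\in A[[s]]$ has size at most $M$ at every $\xi_i$, then $u\in A[s]$ and $\deg_s u\le\sigma M$.*

*Proof.* For $a>\sigma M$, the coefficient of $s^a$ is a rational function that has no poles and vanishes at the $\xi_i$. ∎

### Patching

A *datum* for a finite $p$-group $G$ is a list $(g_i,h_i)_{0\le i\le n}$ with $g_i\in G$ and $h_i\in s\,k[s,x_i^{\pm1}]$. An index $i$ is *idle* if $g_i=1$ and $h_i=0$. We require the index $0$ to be idle. Given a representation $\rho$, write
$$E_i=E_{\rho(g_i)}(h_i),\qquad Z_i=Z_{\rho(g_i)}(h_i).$$

**Lemma 7.** *There is a unique matrix $\mathbf Y_\rho\equiv1\pmod s$ over $A[[s]]$ such that $\mathbf Y_\rho Z_i^{-1}$ contains no negative power of $x_i$ for each $i$, and $\mathbf Y_\rho(\xi_0)=1$. It is unitriangular, and its formation commutes with passing to diagonal blocks of $\rho$.*

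*If the exponents of $x_i$ in $h_i$ lie in $[-M,M]$ for all $i$, then $\mathbf Y_\rho$ can be computed modulo $s^\nu$ in time polynomial in $n$, $M$, $\nu$ and $\log|k|$.*

*Proof.* Suppose that the coefficients of $s^0,\dots,s^{a-1}$ in $\mathbf Y_\rho$ are known. The conditions prescribe the polar part at each $\xi_i$ of the coefficient of $s^a$, and they prescribe its value at $\xi_0$. By partial fractions there is exactly one such coefficient. By induction, for $a\ge1$ it is strictly upper triangular and has poles of order at most $aM$. This recursion is the algorithm. The assertion about blocks follows from uniqueness. ∎

**Definition 8.** Let $\alpha:\Gamma\to G$ be a continuous homomorphism, not necessarily surjective. Let $\sigma,M\ge1$, and fix a datum. A *$(\sigma,M)$-solution* for $\rho$ is a matrix $\mathbf Y\in U_d(A[[s]])$ with $\mathbf Y\equiv1\pmod s$ such that:

* (a) $|\mathbf YZ_i^{-1}|_\sigma\le M$ for every $i$;
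* (b) the matrix $Y=\mathbf Y(\infty)$ has separable algebraic entries, and $\gamma Y=Y\rho(\alpha(\gamma))$ for all $\gamma\in\Gamma$.

The datum is a *$(\sigma,M)$-model* of $\alpha$ if some faithful representation has a $(\sigma,M)$-solution, and each $h_i$ has size and $x_i$-degree at most $M$.

The next proposition shows that one faithful representation controls all the others.

**Proposition 9.** *Given a $(\sigma,M)$-model of $\alpha$, the matrix $\mathbf Y_\rho$ is a $(\sigma,n^{O(1)}M)$-solution for every representation $\rho$. The entries of $\mathbf Y_\rho(\infty)$ are integral over $R$, of degree at most $n^{O(1)}\sigma M$.*

*Proof.* Let $\mathbf Y_0$ be a $(\sigma,M)$-solution for a faithful representation $\rho_0$. Take the map $C$ of Lemma 4 from $\rho_0$ to $\rho$, and put $\mathbf Y=C(\mathbf Y_0)$. Then $\mathbf Y\equiv1\pmod s$, and (b) holds by equivariance. Put $b_i=\mathbf YZ_i^{-1}$. Apply Lemma 5 with $h=h_i$ and $X=\mathbf Y_0Z_{\rho_0(g_i)}(h_i)^{-1}$. It gives $|b_i|_\sigma\le M_1$ for some $M_1=n^{O(1)}M$.

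We now construct $B\in U_d(A[[s]])$, with $B\equiv1\pmod s$, such that each $Bb_i$ has no pole and $(Bb_0)(\xi_0)=1$. For $a<c$ we have
$$(Bb_i)_{ac}=B_{ac}+w_i,\qquad w_i=\sum_{a\le j<c}B_{aj}(b_i)_{jc}.$$
By induction on $c-a$, the entry $B_{ac}$ is determined by the polar parts of the $w_i$ and the constant term of $w_0$.

We claim that $B_{ac}$ has size at most $(c-a)M_1$ at every $\xi_i$. Inductively, the $w_i$ satisfy this bound. Their polar parts and constant terms therefore have $s$-degree at most $\sigma(c-a)M_1$, and so does $B_{ac}$. This bounds the size of the regular part of $B_{ac}$ at each $\xi_i$. Its polar part there is that of $-w_i$. The claim follows.

By uniqueness, $\mathbf Y_\rho=B\mathbf Y$, so (a) holds for $\mathbf Y_\rho$. Lemma 6 gives $B(\infty)\in U_d(R)$, so (b) holds too. Finally,
$$\mathbf Y_\rho F(\mathbf Y_\rho)^{-1}=(Bb_i)\,E_i\,F(Bb_i)^{-1}$$
has size at most $n^{O(1)}M$ at every $\xi_i$. Lemmas 6 and 3 now give the last assertion. ∎

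Let $h_i^-\in A[s]$ be the part of $h_i$ involving negative powers of $x_i$.

**Corollary 10.** *Given a model of $\alpha$ and a homomorphism $\chi:G\to\mathbb F_p$, we have*
$$\chi\circ\alpha=0\iff\sum_{i=1}^n\chi(g_i)\,h_i^-(\xi_0)\in(1-F)(sR).$$

*Proof.* Take $\rho=\begin{pmatrix}1&\chi\\0&1\end{pmatrix}$. The upper right entry of $\mathbf Y_\rho$ is
$$\sum_i\chi(g_i)\sum_{j\ge0}\big(h_i^--h_i^-(\xi_0)\big)^{p^j}.$$
Its value $y\in s\,k[[s]]$ at infinity satisfies $y-y^p=-\sum_i\chi(g_i)h_i^-(\xi_0)$. By Proposition 9, $\gamma y=y+\chi(\alpha(\gamma))$. So $\chi\circ\alpha=0$ exactly when $y\in sR$. ∎

## 4. Lifting a model through an abelian layer

Let $V$ be a faithful right $\mathbb F_p[G]$-module of dimension at most $2n$. We regard $V\rtimes G$ as the group of matrices $\begin{pmatrix}1&v\\0&g\end{pmatrix}$ acting on $\mathbb F_p\oplus V$.

Suppose that we have a $(\sigma,M)$-model of $\alpha:\Gamma\to G$. Let $y\in V\otimes k[[s]]$ have separable integral entries of degree at most $\sigma M$, and suppose that
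$$\gamma y=y\,\alpha(\gamma)+c(\gamma),\qquad c(\gamma)\in V\quad(\gamma\in\Gamma).\tag{1}$$
Then $\widehat\alpha=(c,\alpha)$ is a homomorphism $\Gamma\to V\rtimes G$.

**Proposition 11.** *Let $\widehat G\le V\rtimes G$ be a given subgroup that contains $\widehat\alpha(\Gamma)$ and maps onto $G$. Put $W=\widehat G\cap V$ and $r=\dim W$. Suppose that at least $r$ of the indices $1,\dots,n$ are idle.*

*Then one can compute an $(n^{O(1)}\sigma,\,n^{O(1)}M)$-model of $\widehat\alpha:\Gamma\to\widehat G$ with at most $r$ further non-idle indices. The computation needs $y$ only modulo $s^\nu$, for some $\nu=n^{O(1)}\sigma M$. It takes time polynomial in $n$, $\sigma$, $M$ and $\log|k|$.*

*Proof.* The subspace $W$ is a $G$-submodule. Choose a basis of $V$ in which $G$ is unitriangular and whose last vectors $w_1,\dots,w_r$ span $W$. Let $\mathbf Y$, $Z_i$, $E_i$ be the matrices of §3 for $V$, and put $b_i=\mathbf YZ_i^{-1}$.

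We treat infinity as an additional index, with
$$Z_\infty=\mathbf Y(\infty),\qquad E_\infty=Z_\infty F(Z_\infty)^{-1},\qquad b_\infty=1,\qquad z_\infty=y-(y|_{s=0})Z_\infty.$$
The vector $z_\infty$ is divisible by $s$ and still satisfies (1).

Lift each $g_i$ to an element $\widehat g_i\in\widehat G$, taking $\widehat g_i=1$ at idle indices. Define $z_i$ by
$$Z_{\widehat g_i}(h_i)=\begin{pmatrix}1&z_i\\0&Z_i\end{pmatrix}.$$
For all $i$, including $\infty$, put
$$\varepsilon_i=(z_i-Fz_i)Z_i^{-1},\qquad\Phi_i(\beta)=F(\beta)E_i^{-1}.$$
For finite $i$, the vector $\varepsilon_i$ is the upper right block of $E_{\widehat g_i}(h_i)$ multiplied by $E_i^{-1}$. Its size is therefore at most $n^{O(1)}M$. The entries of $\varepsilon_\infty$ and $E_\infty$ are $\Gamma$-invariant. By Proposition 9 they are polynomials of degree at most $n^{O(1)}\sigma M$.

We seek a vector $\mathbf y\in V\otimes sA[[s]]$ such that
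$$\mathbf y=z_i+\beta_iZ_i\qquad(i=0,\dots,n,\infty),\tag{2}$$
where $\beta_i$ has bounded size for finite $i$, and $\beta_\infty\in V\otimes sR$. Here and below, global quantities are expanded at $\xi_i$ or evaluated at $\infty$, according to the index.

Write $\mathbf y-F\mathbf y=\mathbf a\mathbf Y$. The vectors $\mathbf a$ and $\mathbf y$ determine each other. Since $1-F$ is injective on multiples of $s$, for $\beta_i$ divisible by $s$ the equations (2) are equivalent to
$$\mathbf a\,b_i=\varepsilon_i+(1-\Phi_i)\beta_i\qquad(i=0,\dots,n,\infty).\tag{3}$$
We will solve (3) after changing the datum at $r$ idle indices.

**Step 1: solving modulo $W$.** The action of $\widehat G$ on $\mathbb F_p\oplus V/W$ factors through $G$. We may therefore apply Proposition 9 to it. The resulting solution has the form
$$\begin{pmatrix}1&\bar{\mathbf y}\\0&\bar{\mathbf Y}\end{pmatrix},$$
where $\bar{\mathbf Y}$ is the matrix induced by $\mathbf Y$ on $V/W$. Define $\bar\beta_i$ and $\bar{\mathbf a}$ from $\bar{\mathbf y}$ as above, working modulo $W$. They are divisible by $s$, and they satisfy (3) modulo $W$.

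For finite $i$, condition (a) gives $|\bar\beta_i|_\sigma\le n^{O(1)}M$. Equation (3) then gives a bound of the same form for $\bar{\mathbf a}$.

By condition (b), $\bar{\mathbf y}(\infty)$ obeys (1) modulo $W$, as does $\bar z_\infty$. Hence
$$\bar\beta_\infty=(\bar{\mathbf y}(\infty)-\bar z_\infty)\bar Z_\infty^{-1}$$
is $\Gamma$-invariant. Its entries are therefore polynomials of degree at most $n^{O(1)}\sigma M$.

Lift $\bar{\mathbf a}$ and $\bar\beta_i$ to $V$-valued vectors $\mathbf a^0$ and $\beta_i^0$ by appending $r$ zeros. The errors
$$\delta_i=\mathbf a^0b_i-\varepsilon_i-(1-\Phi_i)\beta_i^0$$
are $W$-valued and divisible by $s$.

Choose an integer $N$, with $M\le N\le n^{O(1)}M$, that bounds the sizes of $b_i$, $E_i^{-1}$, $\beta_i^0$ and $\delta_i$ for finite $i$, and such that $\deg\delta_\infty\le\sigma N$. Put
$$J=2N+2.$$

**Step 2: removing the errors to order $J$.** Choose distinct idle indices $i_1,\dots,i_r$ among $1,\dots,n$. We construct $\omega_1,\dots,\omega_r\in sA[s]$ in turn.

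Let $u_{il}$ be the $w_l$-coordinate of $\delta_i+\big(\sum_{j<l}\omega_jw_j\big)b_i$. We require
$$\omega_l+u_{il}\equiv0\pmod{x_i^J}\quad(i\text{ finite},\ i\ne i_l),\qquad\omega_l(\infty)+u_{\infty l}=0.\tag{4}$$
To achieve this, start with the sum of the prescribed polar parts. There remain $nJ+1$ conditions. By Hermite interpolation, we meet them by adding a polynomial in $1/x_{i_l}$ of degree at most $nJ$. This construction is $k$-linear and is applied separately to each power of $s$.

Put $N_l=N+(l-1)\big((n+1)J+N\big)$. We claim that, at every finite $i$,
$$|u_{il}|_\sigma\le N_l,\qquad|\omega_l|_\sigma\le N_l+(n+1)J.\tag{5}$$

Suppose that the first inequality holds for $l$. The data prescribed in (4) then have $s$-degree at most $\sigma(N_l+J)$, and so does $\omega_l$. There are two cases.

* At $i\ne i_l$, the terms of $\omega_l$ of order less than $J$ are those of $-u_{il}$. The remaining terms have size at most $(N_l+J)-J$. So $|\omega_l|_\sigma\le N_l$.
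* At $i_l$, the pole of $\omega_l$ has order at most $nJ$. So $|\omega_l|_\sigma\le N_l+J+nJ$.

This proves the second inequality for $l$. Since $|b_i|_\sigma\le N$, the first follows for $l+1$. The first inequality holds for $l=1$, so (5) holds by induction.

We now change the datum. For each $l$, let $\widehat g_{i_l}$ be the element $w_l\in W\le\widehat G$. Let $h_{i_l}$ be the part of the expansion of $\omega_l+u_{i_ll}$ of order less than $J$ in $x_{i_l}$.

The element $w_l$ acts trivially on $V$, so this change does not affect $\mathbf Y$, $Z_i$, $E_i$ or $b_i$. It changes $\varepsilon_{i_l}$ from $0$ to $h_{i_l}w_l$. Write $\varepsilon_i'$ and $z_i'$ for the values belonging to the new datum.

Put $\mathbf a=\mathbf a^0+\sum_l\omega_lw_l$, and consider the new errors
$$\eta_i=\mathbf a\,b_i-\varepsilon_i'-(1-\Phi_i)\beta_i^0.$$
They are $W$-valued. Since $b_i$ is unitriangular, the $w_l$-coordinate of $\eta_i$ is $\omega_l+u_{il}$ if $i\ne i_l$, and it is $\omega_l+u_{il}-h_{i_l}$ if $i=i_l$. Put $N'=N_{r+1}+J$, so that $N'\le n^{O(1)}N$. By (4) and (5),
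$$\eta_\infty=0,\qquad\text{and for finite }i:\quad\eta_i\equiv0\pmod{x_i^J},\quad|\eta_i|_\sigma\le N'.$$

**Step 3: removing the errors exactly.** Put $\sigma'=2\sigma(1+N'/J)$. Since $J>N$, we have $\sigma'\le n^{O(1)}\sigma$.

Let $i$ be finite. A monomial $s^ax_i^j$ occurring in $\eta_i$ has $j\ge J$ and
$$a/\sigma\le N'+j\le j(1+N'/J).$$
Thus $a/\sigma'\le j/2$, and so
$$|\eta_i|_{\sigma'}\le-J/2=-(N+1).$$
If $|\beta|_{\sigma'}\le-(N+1)$, then
$$|\Phi_i\beta|_{\sigma'}\le p|\beta|_{\sigma'}+N\le-(N+1).$$
Consequently the $s$-adically convergent sum
$$\beta_i=\beta_i^0+\sum_{j\ge0}\Phi_i^j\eta_i$$
satisfies $|\beta_i|_{\sigma'}\le N$. Put $\beta_\infty=\beta_\infty^0$.

Now (3) holds for the new datum. Hence $\mathbf y=(1-F)^{-1}(\mathbf a\mathbf Y)$ satisfies (2), with $z_i'$ in place of $z_i$. For finite $i$ this says that
$$\begin{pmatrix}1&\mathbf y\\0&\mathbf Y\end{pmatrix}\begin{pmatrix}1&z_i'\\0&Z_i\end{pmatrix}^{-1}=\begin{pmatrix}1&\beta_i\\0&b_i\end{pmatrix},$$
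which gives condition (a). The vector $\mathbf y(\infty)=z_\infty+\beta_\infty Z_\infty$ satisfies (1), which gives condition (b).

The representation $\mathbb F_p\oplus V$ of $\widehat G$ is faithful, and all the $h_i$ have size and $x_i$-degree at most $N'$. So the new datum is a $(\sigma',N')$-model of $\widehat\alpha$.

**Running time.** Only the new datum has to be computed, and Step 3 is not needed for this. The new $h_i$ have $s$-degree at most $\sigma(N'+J)$. It therefore suffices to carry out Steps 1 and 2 modulo $s^\nu$, where $\nu=\lfloor\sigma(N'+J)\rfloor+1$.

These steps consist of two applications of Lemma 7, followed by matrix arithmetic and interpolation. Modulo $s^\nu$, every coefficient that occurs is a rational function of $T$ whose degree is polynomial in $n$, $M$ and $\nu$. This gives the stated time. The cocycle $c$ is never used in the computation. ∎

## 5. Galois groups of Artin–Schreier towers

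A *tower of height $m$* is a chain of $R$-algebras $B_0\subset\dots\subset B_m$ of the following form. The algebra $B_0$ is a finite product of copies of $R$. The algebra $B_{j+1}$ is obtained by replacing each factor $B'$ of $B_j$ with
$$B'[y_1,\dots,y_b]/(y_l-y_l^p-a_l:\ 1\le l\le b),\qquad a_l\in B'.$$
The number $b\ge0$ may depend on $j$ and on the factor.

Each factor has an $R$-basis consisting of the monomials in the adjoined variables with exponents less than $p$. Let $D\ge1$ bound the degrees of all the $a_l$ and of their coordinates in these bases. The tower is *split of rank $n$* if $B_m/sB_m\cong k^n$.

For a split tower, put $X_j=\operatorname{Hom}_R(B_j,k[[s]])$. By Hensel's lemma, $X_j$ is the full geometric generic fibre of $B_j$, and it is identified with the fibre at $s=0$. The group $\Gamma$ acts on $X_j$ through a $p$-group $G_j$.

**Theorem 12.** *Given a split tower of rank $n$ and height $m$, one can compute generators of $G_m\le\operatorname{Sym}(X_m)$ in time $n^{O(m)}(D\log|k|)^{O(1)}$.*

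*Proof.* We compute inductively the group $G_j$, together with an $(n^{O(j)}D,n^{O(j)})$-model of $\alpha_j:\Gamma\to G_j$ that has at most $\log_p|G_j|$ non-idle indices. The group $G_0$ is trivial, and the datum with all indices idle is a $(D,1)$-model.

Suppose that this has been done for $j$. For each $x\in X_j$, choose a solution $y_x\in k[[s]]^{b(x)}$ of the equations $y_l-y_l^p=x(a_l)$. Its entries have degree at most $D$, and Hensel's lemma computes them to any required precision.

This choice identifies $X_{j+1}$ with the set of pairs $(x,v)$, where $x\in X_j$ and $v\in\mathbb F_p^{b(x)}$. The pair $(x,v)$ corresponds to the solution $y_x+v$. Put $V_0=\bigoplus_x\mathbb F_p^{b(x)}$, with action $(vg)_x=v_{gx}$. For $\gamma\in\Gamma$ we have
$$\gamma y_x=y_{\gamma x}+c(\gamma)_x,\qquad c(\gamma)\in V_0.$$
So $y=(y_x)$ satisfies (1).

The group $V_0\rtimes G_j$ acts faithfully on $X_{j+1}$ by $(c,g)(x,v)=(gx,v+c_x)$. Under this action, $\widehat\alpha=\alpha_{j+1}$. To have a faithful $G_j$-module, we regard $V_0$ as a submodule of $V=V_0\oplus\mathbb F_p^{X_j}$, which has dimension at most $2n$.

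Start with $\widehat G=V_0\rtimes G_j$, and repeat the following steps.

1. Apply Proposition 11 to the model of $\alpha_j$ and to $\widehat G$. There are enough idle indices, because a $p$-subgroup of $S_n$ has order at most $p^n$.
2. Compute $\operatorname{Hom}(\widehat G,\mathbb F_p)$. Using Corollary 10 and linear algebra over $\mathbb F_p$, find the subspace of those $\chi$ with $\chi\circ\widehat\alpha=0$.
3. If this subspace contains some $\chi\ne0$, replace $\widehat G$ by $\ker\chi$. Otherwise stop.

The group $\widehat G$ always contains $G_{j+1}$, so it always maps onto $G_j$. Every proper subgroup of a $p$-group lies in the kernel of a nonzero homomorphism to $\mathbb F_p$. So $\widehat G=G_{j+1}$ when we stop, and the last model computed is the one we need.

There are at most $n+1$ rounds. Each starts afresh from the model of $\alpha_j$. Hence $\sigma$ and $M$ grow by a factor $n^{O(1)}$ only once in passing from $j$ to $j+1$. ∎

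## 6. Proof of Theorem 1 in characteristic $p$

We return to the notation of §1. Let $P\le G$ be the wild inertia subgroup. The next lemma holds in either characteristic.

**Lemma 13.** *For each root $x$ of $f$ there is a chain $P=H_0\ge\dots\ge H_m=P_x$ in which each $H_j$ is normal in $H_{j-1}$ with elementary abelian quotient.*

*Proof.* Let $u_1<u_2<\cdots$ be the wild breaks of the factor of which $x$ is a root. Put $H_j=P_xG^{u_j+}$, repeating $P_x$ at the end if necessary. By the definition of the breaks, $H_{j-1}=P_xG^{u_j}$. For $u>0$, the group $G^u/G^{u+}$ is elementary abelian and central in $P/G^{u+}$ [S1, IV §2]. The claim follows. ∎

We use the following theorem of Harbater and Katz–Gabber [Ha1; Ka, §1.4].

> The functor $B\mapsto B\otimes_{k[s]}k((1/s))$ is an equivalence from the finite étale $k[s]$-algebras whose monodromy group is a $p$-group to the finite étale $k((1/s))$-algebras with the same property.

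Let $K=k_0((t))$ and $L=K[X]/(f)$. For a finite extension $k/k_0$ and a divisor $e$ of $|k|-1$, put
$$s=t^{-1/e},\qquad\widetilde K=k((1/s)),\qquad\widetilde L=L\otimes_K\widetilde K,\qquad\Delta=\operatorname{Gal}(\widetilde K/K).$$
Call the pair $(k,e)$ *good* if the following conditions hold:

* $|k|>n$;
* the monodromy group of $\widetilde L/\widetilde K$ is a $p$-group;
* the corresponding $k[s]$-algebra $B\subset\widetilde L$ is split at $s=0$.

There is a good pair with $e\le\tau$ and $[k:k_0]\le\tau n^2$. Indeed, a tame Galois extension of degree at most $\tau$ lies in a field $\widetilde K$ with $e\le\tau$ and $[k:k_0]\le\tau$. Frobenius then acts on the fibre of $B$ at $0$ by a permutation of $p$-power order, hence of order at most $n$. So an extension of $k$ of degree at most $n$ splits this fibre. A further extension of degree at most $n$ makes $|k|>n$.

### Recovering $G$ from $B$

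Fix a good pair, and put $R=k[s]$ and $X=\operatorname{Hom}_R(B,k[[s]])$. Let $\Omega\subset k((s))$ be the field generated by the rings $x(B)$ for $x\in X$.

By the equivalence above, $\Omega$ has just one place over $s=\infty$. This place is totally ramified, because an unramified subextension of the completion would correspond to a constant field extension inside $k((s))$. Hence $\operatorname{Gal}(\Omega/k(s))=P$.

The group $\Delta$ acts on $R$ and on $k[[s]]$, through automorphisms of $k$ and the substitutions $s\mapsto\zeta s$ with $\zeta^e=1$. By full faithfulness, its action on $\widetilde L$ preserves $B$. It therefore acts on $X$ by $x\mapsto\delta\circ x\circ\delta^{-1}$, and it preserves $\Omega$. Consequently $\Omega/k_0(t)$ is Galois, with
$$\operatorname{Gal}(\Omega/k_0(t))=P\rtimes\Delta.$$
This whole group is the decomposition group at $t=0$.

By Galois descent, $X$ is the set of geometric points of the $k_0(t)$-algebra $(B\otimes_Rk(s))^\Delta$. The completion of this algebra at $t=0$ is $L$. So $G$ is generated by the actions of $P$ and $\Delta$ on $X$. Its inertia subgroup is generated by $P$ and the substitutions $s\mapsto\zeta s$. The Frobenius of $k/k_0$ gives a Frobenius element.

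Once $B$ is known, the action of $\Delta$ can be read from $B/sB$. By Theorem 12, it remains only to present $B$ as a tower of height $m$ with a polynomial degree bound.

### Computing the tower

We work in each field factor $L'$ of $\widetilde L$. Put $L_0=\widetilde K$, and let $L_{j+1}$ be the largest elementary abelian $p$-extension of $L_j$ inside $L'$. By induction, $L_j$ contains the fixed field of the group $H_j$ of Lemma 13. So $L_m=L'$.

Let $d\ge1$ bound the discriminant exponent of $\widetilde L/\widetilde K$. We may take $d\le\tau\ell$. Suppose that the $R$-algebra $B'$ corresponding to $L_j$ has been found. It is the coordinate ring of a curve with one point at infinity, and this point is $k$-rational. By Riemann–Hurwitz, the genus $g$ of the curve satisfies $2g\le d$.

By the equivalence, every Artin–Schreier class of $L_j$ is represented by an element $a\in B'$. Suppose that the class splits in $L'$, and choose $a$ with least pole order. We claim that this pole order is at most $pd$.

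* If the pole order were $pq$ with $q\ge d$, Riemann–Roch would give an element $b\in B'$ with pole order $q$. After scaling $b$, adding $b-b^p$ to $a$ would lower the pole order.
* If the pole order is prime to $p$, it is the ramification break of the cyclic extension defined by $a$. It is then at most the discriminant exponent of that extension, which is at most $d$.

This proves the claim. So all the elements $a$ and $y$ in the tower may be taken of degree at most $pd$. The trace form of $B'/R$ has determinant in $k^\times$. By Cramer's rule, the coordinates of $a$ in the monomial basis therefore have degree at most $n^{O(1)}d$.

Now solve
$$y-y^p\equiv a\pmod{\mathfrak m_{L'}},\qquad y\in L'/\mathfrak m_{L'},\quad a\in B',$$
subject to these bounds. This is an $\mathbb F_p$-linear system of polynomial size. Each solution lifts uniquely to an exact solution. Take a basis of the solution space modulo the solutions with $y\in B'$. It gives independent Artin–Schreier generators of $L_{j+1}/L_j$, and hence the next layer of the tower.

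For a good pair, this produces the tower in time $(n\tau\ell)^{O(1)}$, with $D\le n^{O(1)}\tau\ell$. To find a good pair, run the procedure on every pair in the range above. Abandon a pair unless it yields, within the time bound, a split tower with $B_m\otimes_R\widetilde K=\widetilde L$.

Together with Theorem 12, this proves Theorem 1 in characteristic $p$, with the better bound
$$n^{O(m)}(\tau\ell)^{O(1)}.\tag{6}$$
The only property of $m$ that we used is the conclusion of Lemma 13. This depends only on the permutation group $P$. ∎

## 7. Proof of Theorem 1 for $p$-adic fields

Let $K$ be a finite extension of $\mathbb Q_p$, with uniformizer $\pi$, and put $e=e_K$. Then $\mathcal O_K/p\cong k_0[t]/(t^e)$, with $\pi$ corresponding to $t$. Deligne's theorem on close local fields [De, §§1–3] gives the following.

> The category of finite étale $K$-algebras on which the ramification group $G_K^e$ acts trivially is equivalent to the corresponding category over $k_0((t))$. The equivalence respects ramification groups and residue fields. It sends the field defined over an unramified extension by an Eisenstein polynomial $X^d+\pi\sum a_iX^i$ to the field defined over the corresponding unramified extension by $X^d+t\sum a_i'X^i$. Here $a_i'$ modulo $t^e$ corresponds to $a_i$ modulo $p$.

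Let $u$ be the largest upper ramification break of the splitting field of $f$. Deligne's theorem applies when $u<e$. We will reach this situation by a base change that leaves the Galois group unchanged.

**Lemma 14.** *We have $u\le2me$.*

*Proof.* Define $P^{(0)}=P$, and let $P^{(j+1)}$ be the Frattini subgroup of $P^{(j)}$. By Lemma 13, $P^{(m)}\le P_x$ for every root $x$, so $P^{(m)}=1$. Let $K_j$ be the fixed field of $P^{(j)}$ in the splitting field. Let $u_j$ be the largest upper break of $K_j/K$, with $u_0=0$.

The extension $K_{j+1}/K_j$ is elementary abelian. Its upper breaks are therefore at most $pe_{K_j}/(p-1)\le2e_{K_j}$ [S1, IV §2, Exercise 3].

For $v>u_j$ we have $G_K^v=G_{K_j}^{\psi(v)}$, where $\psi$ is the Herbrand function $\psi_{K_j/K}$. Moreover $\psi(v)\ge e(K_j/K)(v-u_j)$. Hence $u_{j+1}\le u_j+2e$. ∎

Let $Q$ be the least power of $p$ such that $Q\ge p^2$ and $Q-1>\tau^2$.

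**Lemma 15.** *One can write down a totally ramified extension $K'/K$ of degree $Q$ with the following properties.*

1. *The Galois group of $f$ over $K'$ is $G$, with the same inertia subgroup, wild inertia subgroup and Frobenius coset.*
2. *If $u'$ is the largest upper break of the splitting field of $f$ over $K'$, then*
$$\frac{u'}{e_{K'}}\le\max\Big(\frac{u}{Qe},\ \frac ue-1+\frac1e\Big).$$

*Proof.* For $b\in\{1,Q-1\}$, consider the extension $K'$ defined by the trinomial
$$X^Q+(-1)^b\pi^eX^{Q-b}+(-1)^Q\pi.$$
By [FK, Remark 4.2 and Proposition 2.4], it has the single break $\mathcal B=i_0/(Q-1)$, where $i_0=Qe-b$. Its Herbrand function is
$$\psi_{K'/K}(v)=\max(v,\,Qv-i_0).$$

For the two values of $b$, the integer $i_0$ is congruent modulo $Q-1$ to $e-1$ and to $e$ respectively. The two values of $\gcd(i_0,Q-1)$ are therefore coprime divisors of $Q-1$. Choose $b$ so that this gcd is at most $\sqrt{Q-1}$. Then the denominator of $\mathcal B$ is prime to $p$ and greater than $\tau$.

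Let $S$ be the splitting field of $f$ over $K$. The denominator of any upper break of $S/K$ divides $e(S/K)$, and the prime-to-$p$ part of $e(S/K)$ is at most $\tau$. So $\mathcal B$ is not a break of $S/K$.

Let $K^{\rm t}$ be the maximal tame extension of $K$. By [FK, Proposition 7.3], the splitting field of the trinomial is the compositum of $K'$ with a tame extension of $K$. So $K'K^{\rm t}/K$ is Galois, and its only positive break is $\mathcal B$.

If $SK^{\rm t}\cap K'K^{\rm t}$ were larger than $K^{\rm t}$, it would have the break $\mathcal B$ over $K$, and so would $S$. Hence this intersection is $K^{\rm t}$. It follows that the wild inertia group of $K'$ maps onto $P$. Since $K'/K$ is totally wildly ramified, $G_K=G_{K'}G_K^{0+}$. This gives (1).

Finally, $G_{K'}^{\psi_{K'/K}(v)}=G_{K'}\cap G_K^v$ [De, Appendix]. So $u'\le\psi_{K'/K}(u)$. Divide by $e_{K'}=Qe$ and use $b<Q$ to obtain (2). ∎

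Apply Lemma 15 successively $4m$ times. By (1), the bound $\tau$ stays valid throughout. By Lemma 14, the ratio $u/e$ starts at no more than $2m$, and by (2) it never increases.

After the first application we have $e\ge2$. Each later application then lowers $u/e$ by at least $1/2$, as long as $u/e\ge1$. At the end, therefore, $u<e$.

The total degree of the base change is $Q^{4m}=(n\tau)^{O(m)}$. Over the resulting field, present each factor of $f$ by an unramified extension and an Eisenstein polynomial, and apply Deligne's theorem.

We obtain an explicit étale algebra over $k_0((t))$ with the same permutation group, the same inertia and wild inertia subgroups, and the same Frobenius coset. The length of its description and its discriminant exponent are at most $(n\tau)^{O(m)}\ell^{O(1)}$. The permutation group $P$ is unchanged, so the conclusion of Lemma 13 still holds with the original $m$.

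The algorithm of §6 uses only the étale algebra $L$, so it applies. By (6), the total time is $(n\tau)^{O(m)}\ell^{O(1)}$. This proves Theorem 1. ∎
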